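# Schläfli's bound is asymptotically exact for polynomial and many-valued threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of Boolean polynomial threshold functions of degree at most $d$ in $n$ variables is asymptotic to Schläfli's upper bound, uniformly for $1\le d\le 10^{-4}n$. This confirms a conjecture of Anthony and of Baldi and Vershynin in a linear range of degrees. For $d\ge2$, the count in this range was known only up to a factor $2^{O(n^2)}$. We also prove that the number of threshold functions of $k$-valued logic is $(2+o(1))k^{n^2}/n!$ as $n\to\infty$, uniformly in $k\ge2$. Both results follow from general theorems about real vector configurations, proved by incidence geometry.

## 1. Introduction

Let $X\subset\mathbb R^m$ consist of $N$ nonzero, pairwise nonparallel vectors. Write $\operatorname{ch}(X)$ for the number of chambers of the arrangement $\{x^\perp:x\in X\}$. This is the number of strict sign patterns of linear forms on $X$. Schläfli's bound (see [8]) is

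$$\operatorname{ch}(X)\le Q(N,m):=2\sum_{i=0}^{m-1}\binom{N-1}{i},$$

with equality in general position. The basic counting problems of threshold logic ask how much is lost in two highly degenerate configurations.

* The number $P(k,n)$ of threshold functions on $\{0,\dots,k-1\}^n$ is $\operatorname{ch}(X)$ for the vectors $(1,x)$. Here $N=k^n$ and $m=n+1$.
* The number $T_{n,d}$ of functions on $\{0,1\}^n$ that are signs of real polynomials of degree at most $d$ is $\operatorname{ch}(X)$ for the vectors $\phi(x)=(\prod_{i\in S}x_i)_{|S|\le d}$. Here $N=2^n$ and $m=m_{n,d}:=\sum_{i\le d}\binom ni$.

### Previous results

Alekseyev [1] gave an exact formula and asymptotics for $P(k,2)$, and noted the difficulty of higher dimensions. Zuev [23], using Odlyzko's theorem [18], proved $\log_2P(2,n)\sim n^2$. Irmatov and Kovijanić [12] extended this logarithmic asymptotic to $k$-valued logic. Kahn, Komlós and Szemerédi [14] found $P(2,n)$ up to a factor $2^{O(n)}$. Recently Xie [22] proved

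$$P(2,n)=2\binom{2^n-1}{n}\bigl(1+O(n^{-99})\bigr).$$

Irmatov had earlier claimed this leading term; see [13, 22] for the status of his argument. I know of no asymptotic formula as $n\to\infty$ for any $k\ge3$.

Baldi and Vershynin [5, Conjecture 8.2], following Anthony [2], state the conjecture that $T_{n,d}\sim Q(2^n,m_{n,d})$ for every degree. It is known for $d=1$ [22] and for $d\ge\lceil n/2\rceil$, where both sides are asymptotic to the number of all Boolean functions [3].

In the other degrees, Baldi and Vershynin proved that the logarithms are asymptotic for fixed $d$, and Anthony [4] proved this for all $d$. For $2\le d\le10^{-4}n$, the best bound on the ratio is Anthony's $Q/T_{n,d}\le2^{O(n^2)}$ [4, Theorem B].

### New results

**Theorem 1.** As $n\to\infty$, uniformly for $1\le d\le10^{-4}n$ and with $m=m_{n,d}$,

$$T_{n,d}=(1+o(1))\,Q(2^n,m)=(2+o(1))\binom{2^n-1}{m-1}.$$

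**Theorem 2.** As $n\to\infty$, uniformly for all $k\ge2$,

$$P(k,n)=(2+o(1))\,\frac{k^{n^2}}{n!}.$$

We deduce these from two general theorems. Throughout, "whp" means with probability tending to 1.

**Theorem 3 (counting criterion).** Fix $\kappa>0$. Consider a sequence of sets $X\subset\mathbb R^m$ as above, with $m\to\infty$. Let $x_1,\dots,x_m$ be independent and uniform in $X$. Assume:

* **(A)** Whp the $x_i$ are distinct, and $X\cap\operatorname{span}\{x_i:i\in I\}=\{x_i:i\in I\}$ for every $I\subset[m]$ with $|I|\le\kappa m$.
* **(B)** $\mathbb P(x_m\in\operatorname{span}(x_1,\dots,x_{m-1}))\to0$.

Then $\operatorname{ch}(X)=(1+o(1))Q(N,m)=(2+o(1))\binom{N-1}{m-1}$.

Call a finitely supported probability measure $\mu$ on $\mathbb R^D$ **$\lambda$-spread** if $\mu(V)\le\lambda^{\operatorname{codim}V}$ for every linear subspace $V$.

**Theorem 4 (nonsingularity).** Fix $\lambda\in(0,1)$. The probability that $D$ independent samples from a $\lambda$-spread measure on $\mathbb R^D$ are linearly dependent tends to 0 as $D\to\infty$, uniformly over all such measures.

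Theorem 4 contains Komlós's theorem [16] on random $0/1$ matrices, but assumes no independence between coordinates. It is false over finite fields, as the uniform measure on $\mathbb F_q^D$ shows. For independent entries, much sharper bounds are known [10, 13].

Along the way we show that $m_{n,d}$ random vertices of the cube whp form an interpolation set for real polynomials of degree at most $d$, for all $d\le10^{-4}n$. Luh [17] treats this independence problem at fixed degree.

### The method

We show that the hyperplane spanned by $m-1$ random points of $X$ typically contains only boundedly many further points. Project from all but two of the sample points. Further points in the span then become further points on a random line. A Sylvester–Gallai type inequality excludes them while the codimension is a large constant. The Szemerédi–Trotter theorem shows that each remaining step multiplies their number by a bounded factor.

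Theorem 4 uses the same two inequalities and a descent argument. It lets us deduce (B) for polynomials from estimates modulo 2.

Below, $C$ denotes an absolute constant whose value may change.

## 2. Two weighted incidence inequalities

A *weight* is a finitely supported measure $w$ of total mass $|w|\le1$ on the projective space of $\mathbb R^j$. Write $\ell_{xy}$ for the line through distinct points $x,y$. Call $w$ *balanced* if $w(V)<|w|\dim V/j$ for every proper nonzero linear subspace $V$. Sums over pairs are over ordered pairs.

The first lemma uses radial isotropic position, as in Forster [9]. It is in the spirit of the robust Sylvester–Gallai theorems of [6].

**Lemma 5.** If $w$ is balanced, then

$$\sum_{x\ne y}w(x)w(y)\,\frac{w(\ell_{xy})-w(x)-w(y)}{w(\ell_{xy})}\le\frac4j .$$

*Proof.* We may assume $|w|=1$. Represent points by unit vectors. We first recall why a linear change of coordinates, followed by renormalization, gives $\sum_xw(x)xx^{\mathsf T}=I/j$.

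The support is finite and $w$ is balanced. Hence there are $\rho,\eta\in(0,1)$ such that the points within distance $\rho$ of any proper nonzero subspace $V$ have mass at most $\dim V/j-\eta$.

Let $A$ have determinant 1 and singular values $\sigma_1\ge\dots\ge\sigma_j$. Let $V_i$ be spanned by its last $j-i$ right singular vectors. If $i$ is the least index with $\operatorname{dist}(x,V_i)>\rho$, then $|Ax|\ge\rho\sigma_i$. Summation by parts gives

$$\sum_xw(x)\log|Ax|\ge\log(\rho\sigma_1)-\sum_{i<j}\Bigl(\frac{j-i}j-\eta\Bigr)\log\frac{\sigma_i}{\sigma_{i+1}}=\log\rho+\eta\log\frac{\sigma_1}{\sigma_j}.$$

So the left side attains a minimum over such $A$. Stationarity at the minimum is the required identity for the vectors $Ax/|Ax|$.

In these coordinates, $\sum_{x,y}w(x)w(y)\langle x,y\rangle^2=1/j$. Three unit vectors in a plane have a Gram matrix of trace 3 and rank at most 2. Its squared entries sum to at least $9/2$, so

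$$\langle x,y\rangle^2+\langle y,z\rangle^2+\langle z,x\rangle^2\ge\tfrac34 .$$

The sum in the lemma therefore equals

$$\sum_\ell\frac1{w(\ell)}\sum_{\substack{x,y,z\in\ell\\ \text{distinct}}}w(x)w(y)w(z)\le4\sum_\ell\sum_{x\ne y\in\ell}w(x)w(y)\langle x,y\rangle^2\le\frac4j.\qquad\square$$

The Szemerédi–Trotter theorem [21] says that, for $u\ge2$, a set of $p$ points in the real plane has at most $C(p^2/u^3+p/u)$ lines containing at least $u$ of them. By generic projection, this holds in every real projective space.

**Lemma 6.** Let $w$ be any weight, $K\ge4$ and $\delta>0$. The pairs $x\ne y$ with

$$K\max(w(x),w(y))<w(\ell_{xy})\le\delta$$

have total $w\otimes w$ mass at most $C(K^{-1/2}+\delta)$.

*Proof.* Put $t=\sqrt K$ and $P_i=\{x:2^{-i-1}<w(x)\le2^{-i}\}$. Let $p_i=|P_i|$ and $n_i(\ell)=|P_i\cap\ell|$. Then $\sum_i2^{-i}p_i\le2$. Call class $i$, and each of its points on $\ell$,

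* *dense* on $\ell$ if $n_i(\ell)>2\sqrt{p_i}$;
* *medium* on $\ell$ if $t\le n_i(\ell)\le2\sqrt{p_i}$;
* *sparse* on $\ell$ otherwise.

We split the pairs in the statement into three kinds.

*One point is dense.* Two lines share at most one point. So a nonempty class $i$ is dense on fewer than $\sqrt{p_i}$ lines, since $\lceil\sqrt{p_i}\rceil$ such lines would cover more than $p_i$ points. It follows that $\sum n_i(\ell)\le2p_i$ over these lines. These pairs have mass at most $2\delta\sum_i2^{-i}\cdot2p_i\le8\delta$.

*Both points are medium.* Szemerédi–Trotter and dyadic summation give $\sum n_i(\ell)^2\le Cp_i^2/t$, summed over the lines on which $i$ is medium. By Minkowski's inequality, these pairs have mass at most

$$\sum_\ell\Bigl(\sum_{i\text{ medium on }\ell}2^{-i}n_i(\ell)\Bigr)^2\le\Bigl(\sum_i2^{-i}p_i\sqrt{C/t}\Bigr)^2\le\frac{4C}t.$$

*One point, say $x$, is sparse.* The sparse points on $\ell$ of weight below $w(\ell)/K$ have total weight at most $4tw(\ell)/K$, by summing a geometric series. Fix $y$. Each relevant line through $y$ satisfies $w(\ell)\le2(w(\ell)-w(y))$, so the weights of these lines sum to at most 2. Counting both orders, these pairs have mass at most $16t/K$. $\square$

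## 3. Growth of a random span

Let $x_1,x_2,\dots$ be independent samples from a finitely supported probability measure $\mu$ on $\mathbb R^m$. Put

$$F_r=\operatorname{span}(x_1,\dots,x_r),\qquad M_r=\mu(F_r).$$

Let $\mathcal I_r$ be the event that $x_1,\dots,x_r$ are linearly independent. On $\mathcal I_r$, let $C_z\subset[r]$ be the support of the unique expansion of $z\in F_r$.

In the *uniform case*, $\mu$ is uniform on a set $X$ of size $N$. There, on $\mathcal I_r$, the number $e_r=NM_r-r$ counts the *extra points*: the points of $X\cap F_r$ other than $x_1,\dots,x_r$.

Given $\mathcal I_{r-2}$, push $\mu$ forward to $\mathbb R^m/F_{r-2}$ and discard the mass at the origin. This gives a weight $w$ in dimension $m-r+2$. The event $\mathcal I_r$ says that $x_{r-1},x_r$ define distinct projective points. Each pair of distinct points $(x,y)$ has conditional probability $w(x)w(y)$.

The same construction works for any indices $a\ne b$ in $[r]$ in place of $r-1,r$. Let superscripts indicate omitted sample points. On $\mathcal I_r$, the line $\ell$ through the images of $x_a,x_b$ satisfies

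$$
\begin{gathered}
w(x_a)=M_r^{b}-M_r^{ab},\qquad w(\ell)=M_r-M_r^{ab},\\
w(\ell)-w(x_a)-w(x_b)=\mu\{z\in F_r:a,b\in C_z\}.
\end{gathered}\tag{1}
$$

**Lemma 7.** Let $3\le r\le m$.

(a) Let $\theta$ be the probability that $\mathcal I_{r-2}$ holds and $w$ is not balanced. Let $\Psi=M_r$, or, in the uniform case, $\Psi=(e_r+2)/N$. Then

$$\mathbb E\Bigl[\frac{\mathbf 1_{\mathcal I_r}}{\Psi}\sum_{z\in F_r}\mu(z)\frac{|C_z|(|C_z|-1)}{r(r-1)}\Bigr]\le\frac4{m-r+2}+\theta .$$

(b) Let $\Phi_r=M_r$, or, in the uniform case, $\Phi_r=(e_r+1)/N$. For $K\ge4$ and $\delta>0$,

$$\mathbb P(\mathcal I_r,\ M_r\le\delta,\ \Phi_r>2K\Phi_{r-1})\le C(K^{-1/4}+\delta^{1/2})+\frac1r .$$

*Proof.* (a) By (1), $w(\ell)\le\Psi$ for either choice of $\Psi$. Lemma 5 therefore gives

$$\mathbb E\bigl[\mathbf 1_{\mathcal I_r}\Psi^{-1}\mu\{z\in F_r:a,b\in C_z\}\bigr]\le\frac4{m-r+2}+\theta .$$

Average over $a\ne b$.

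(b) On the event $\mathcal I_r\cap\{M_r\le\delta\}$, let $Z$ count the indices $a$ with $\Phi_r>2K\Phi_r^a$. Off this event put $Z=0$. By symmetry, the probability in question is $\mathbb EZ/r$.

Suppose $a\ne b$ are both counted. For either choice of $\Phi$, (1) gives

$$w(x_a)\le\Phi_r^b<\frac{\Phi_r}{2K},\qquad w(x_b)<\frac{\Phi_r}{2K},\qquad \delta\ge w(\ell)\ge\Phi_r-\Phi_r^{ab}>\frac{\Phi_r}2 .$$

Lemma 6 now yields $\mathbb E[Z(Z-1)]\le Cr^2(K^{-1/2}+\delta)$. Finish with $Z\le1+\sqrt{Z(Z-1)}$ and Jensen's inequality. $\square$

## 4. Proof of Theorem 3

The sample points are distinct whp, so $m^2/N\to0$. Hence

$$Q(N,m)\sim2\binom{N-1}{m-1}\sim2\binom N{m-1}.$$

Only the lower bound on $\operatorname{ch}(X)$ needs proof.

**Step 1: the sample is independent whp.** On the event in (A), every minimal dependent subset of the sample has more than $\kappa m$ elements. Each of these lies in the span of the other sample points. By (B) and symmetry, the expected number of such points is $o(m)$. Thus $\mathbb P(\mathcal I_m)\to1$.

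**Step 2: extra points are unlikely at large constant codimension.** Fix $j\ge3$ and put $r=m-j+2$. Suppose $\mathcal I_{r-2}$ holds and $w$ is not balanced. Then some proper subspace of $\mathbb R^m/F_{r-2}$ has mass at least $1/(2j)$. With conditional probability at least $(2j)^{-j}$, the remaining $j$ sample points all fall in it, and then $\mathcal I_m$ fails. By Step 1, $\theta=o(1)$ in Lemma 7(a).

On the event in (A), every extra point has $|C_z|>\kappa m$. Take $\Psi=(e_r+2)/N$. If $\mathcal I_r$ and the event in (A) hold and $e_r\ge1$, then the variable in Lemma 7(a) is at least $\kappa^2/4$ for large $m$. Therefore

$$\mathbb P(e_{m-j+2}\ge1)\le\frac{16}{\kappa^2j}+o(1).$$

**Step 3: the last steps.** Condition (B) says that $\mathbb EM_{m-1}\to0$. So for each fixed $\delta>0$, whp $M_r\le\delta$ for all $r<m$. Apply Lemma 7(b) for $m-j+2<r<m$. Let $m\to\infty$ and then $\delta\to0$. This gives

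$$\limsup\mathbb P\bigl(e_{m-1}+1>(2K)^j\bigr)\le\frac{16}{\kappa^2j}+CjK^{-1/4}.$$

Choosing first $j$ and then $K$ large shows that $e_{m-1}$ is bounded in probability.

Consequently, all but a fraction $o(1)$ of the $(m-1)$-subsets $S\subset X$ are *good*: $S$ is independent, has at most $\sqrt m$ extra points, and each extra point has $|C_z|>\kappa m$.

**Step 4: counting chambers.** Order $X$ linearly. A *broken circuit* is a minimal dependent set with its least element removed. By the theorems of Whitney and Zaslavsky (see [20]), $\operatorname{ch}(X)$ is the number of subsets of $X$ containing no broken circuit. We average over a uniformly random order, a device also used by Irmatov [11].

A good set $S$ contains a broken circuit only if some extra point $z$ precedes all the points indexed by $C_z$. This has probability at most $\sqrt m/(\kappa m)$. The least element $x_*$ of $X$ lies in $S$ with probability $(m-1)/N$.

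So for some order, $(1-o(1))\binom N{m-1}$ good sets contain neither $x_*$ nor a broken circuit. No broken circuit contains $x_*$. Hence each such $S$ contributes both $S$ and $S\cup\{x_*\}$ to the count, and

$$\operatorname{ch}(X)\ge(2-o(1))\binom N{m-1}.\qquad\square$$

## 5. Proof of Theorem 4

We use the notation of Section 3 in dimension $D$. Suprema over $\mu$ run over $\lambda$-spread measures. The image of a $\lambda$-spread measure in any quotient space is $\lambda$-spread. Also,

$$M_{D-j}\le\lambda^j,\qquad\mathbb P(\mathcal I_{D-j}\text{ fails})\le\frac{\lambda^j}{1-\lambda}.\tag{2}$$

We first show that a random span of large constant codimension usually has far less mass than (2) permits.

**Lemma 8.** There are numbers $\eta_J\to0$, depending only on $\lambda$ and $J$, such that for all large $J$ and **every** $\tau>0$,

$$\limsup_{D\to\infty}\ \sup_\mu\ \mathbb P(M_{D-J}>\tau)\le\eta_J .$$

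*Proof.* For large $j$, every $\lambda$-spread measure on $\mathbb R^j$ gives a balanced weight. Indeed, $\lambda^{j-i}<(1-\lambda^j)i/j$ holds for $i=1$ and $i=j-1$, and hence between them by convexity. So $\theta=0$ below.

Fix $L>J$. For $J\le j<L$, put $r=D-j$ and $\rho_j=M_r/M_{r-1}\ge1$. On $\mathcal I_r$,

$$\frac1r\sum_{a\le r}\Bigl(1-\frac{M_r^a}{M_r}\Bigr)=\frac1{M_r}\sum_{z\in F_r}\mu(z)\frac{|C_z|}r .$$

Use symmetry, the inequality $u\le1+\sqrt{u(u-1)}$ for $u=|C_z|$, Jensen's inequality and Lemma 7(a). They give

$$\mathbb E\bigl[\mathbf 1_{\mathcal I_r}(1-1/\rho_j)\bigr]\le\frac2{\sqrt j}+\frac1r.\tag{3}$$

Lemma 7(b), with $K=j^8$ and $\delta=\lambda^j$, gives

$$\mathbb P(\mathcal I_r,\ \rho_j>2j^8)\le C(j^{-2}+\lambda^{j/2})+\frac1r .$$

Let $\mathcal G$ be the event that $\mathcal I_{D-J}$ holds and $\rho_j\le2L^8$ for all $J\le j<L$. As $D\to\infty$, it fails with probability at most $\eta_J+o(1)$, where

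$$\eta_J=\frac{\lambda^J}{1-\lambda}+C\sum_{j\ge J}(j^{-2}+\lambda^{j/2}).$$

For $\rho\ge1$ we have $\log\rho\le(1+\log\rho)(1-1/\rho)$. So (3) yields, for large $D$,

$$\mathbb E\Bigl[\mathbf 1_{\mathcal G}\sum_{J\le j<L}\log\rho_j\Bigr]\le C\sqrt L\log L .$$

By (2), $M_{D-J}\le\lambda^L\prod_{J\le j<L}\rho_j$. Markov's inequality now gives

$$\limsup_{D\to\infty}\ \sup_\mu\ \mathbb P(M_{D-J}>\lambda^{L/2})\le\eta_J+O_\lambda(L^{-1/2}\log L).$$

Let $L\to\infty$. $\square$

The next lemma attaches a subspace to each point. Any fixed subspace containing the point usually contains the attached subspace as well.

**Lemma 9.** Let $\nu$ be a finitely supported measure of total mass $|\nu|$ on a $j$-dimensional space $E$, and let $\varepsilon>0$. One can assign a subspace $V(x)\ni x$ to each support point, using at most $(1+1/\varepsilon)^j$ distinct subspaces, so that every subspace $U$ satisfies

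$$\nu\{x\in U:V(x)\not\subset U\}\le j\varepsilon|\nu|.$$

*Proof.* Induct on $j$; the case $j=0$ is trivial. As long as some hyperplane contains remaining support points of mass greater than $\varepsilon|\nu|$, remove those points as one piece. There are at most $1/\varepsilon$ pieces.

Apply the induction hypothesis to each piece inside its hyperplane. Put $V(x)=E$ for the points left over. For any $U$, the leftover points contribute at most $\varepsilon|\nu|$, and the pieces together contribute at most $(j-1)\varepsilon|\nu|$. The number of subspaces is at most $1+\varepsilon^{-1}(1+1/\varepsilon)^{j-1}\le(1+1/\varepsilon)^j$. $\square$

*Proof of Theorem 4.* Fix $\delta>0$. For integers $s\ge-1$, define

$$\pi(D,s)=\sup_\mu\mathbb P\bigl(F_{D+s}\ne\mathbb R^D,\ M_{D+s}\ge\delta\bigr),\qquad\pi(s)=\limsup_{D\to\infty}\pi(D,s).$$

We show that $\pi(s)\to0$ as $s\to\infty$, and that $\pi(s)\le\pi(s+1)$.

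**Decay.** Let $G_j$ count the draws that fail to enlarge the span while its codimension is $j$. Conditionally on the past, $\mathbb P(G_j\ge g)\le\lambda^{jg}$. Hence

$$\mathbb E\,\lambda^{-\frac12\sum_jG_j}\le\prod_{j\ge1}(1-\lambda^{j-1/2})^{-1}<\infty .$$

If $D+s$ draws fail to span, then $\sum_jG_j>s$. So $\pi(s)=O_\lambda(\lambda^{s/2})$.

**Descent.** Fix $s$, and an integer $L$ with $\lambda^L\le\delta/2$. Let $j$ be large and let $\nu$ be $\lambda$-spread on $\mathbb R^j$. Take $V(\cdot)$ from Lemma 9 with $\varepsilon=j^{-3}$. Put $q=j+s$, draw $y_1,\dots,y_{q+1}$ independently from $\nu$, and set

$$H=\operatorname{span}(y_1,\dots,y_q),\qquad B=\{i\le q:V(y_i)\not\subset H\}.$$

Let $\mathcal B$ be the event that, for some $i\le q+1$, the span of the other $q$ points contains $y_i$ but does not contain $V(y_i)$. Lemma 9 gives $\mathbb P(\mathcal B)\le(q+1)/j^2$.

Condition on $y_1,\dots,y_q$, and suppose $\nu(H)\ge\delta$ and $|B|\ge L$. We claim that $\mathcal B$ has conditional probability at least $\delta/2$. There are two cases.

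* Some $y_i$ with $i\in B$ lies in the span of the other points among $y_1,\dots,y_q$. Then $\mathcal B$ occurs whenever $y_{q+1}\in H$.
* No such $y_i$ exists. Then $H_0=\operatorname{span}\{y_i:i\le q,\ i\notin B\}$ has codimension at least $L$, so $\nu(H\setminus H_0)\ge\delta/2$. If $y_{q+1}\in H\setminus H_0$, its expansion uses some $y_i$ with $i\in B$. The $q$ points other than $y_i$ then span $H$, so $\mathcal B$ occurs.

This proves the claim. By symmetry we also have $\mathbb P(1\in B,\ |B|<L)\le L/q$. Together these give

$$\mathbb P\bigl(\nu(H)\ge\delta,\ V(y_1)\not\subset H\bigr)\le\frac{2(q+1)}{\delta j^2}+\frac Lq=O_{\lambda,\delta,s}(1/j).\tag{4}$$

Now condition on $y_1$ and suppose $\dim V(y_1)\ge2$. Choose a two-dimensional subspace $W$ with $y_1\in W\subset V(y_1)$. If $V(y_1)\subset H$, then the images of the other $q-1=(j-2)+(s+1)$ points span $H/W$ in $\mathbb R^j/W$. They span a proper subspace of mass at least $\delta$ with probability at most $\pi(j-2,s+1)$.

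To bound the probability that $\dim V(y_1)\le1$, put $\tau=j^{-1}(1+j^3)^{-j}$. The subspaces $V(x)$ of mass at most $\tau$ have total mass at most $1/j$. So

$$\mathbb P(\dim V(y_1)\le1)\le\nu\{0\}+\frac1j+\nu\{x:\nu(\mathbb Rx)>\tau\}.$$

Combining these two bounds with (4),

$$\mathbb P\bigl(H\ne\mathbb R^j,\ \nu(H)\ge\delta\bigr)\le\pi(j-2,s+1)+\nu\{x:\nu(\mathbb Rx)>\tau\}+O_{\lambda,\delta,s}(1/j).\tag{5}$$

Take a $\lambda$-spread $\mu$ on $\mathbb R^D$. On $\mathcal I_{D-j}$, apply (5) to the image $\nu$ of $\mu$ in $\mathbb R^D/F_{D-j}$. The expectation of the middle term on the right is at most $\mathbb P(M_{D-j+1}>\tau)$. Let $D\to\infty$, using (2) and Lemma 8:

$$\pi(s)\le\pi(j-2,s+1)+\eta_{j-1}+O_{\lambda,\delta,s}(1/j).$$

Letting $j\to\infty$ gives $\pi(s)\le\pi(s+1)$.

**Conclusion.** Decay and descent force $\pi(-1)=0$ for every $\delta>0$. Since $F_{D-1}$ is always proper, $\sup_\mu\mathbb EM_{D-1}\to0$. Finally,

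$$\mathbb P(\mathcal I_D\text{ fails})\le\sum_{j=1}^D\mathbb EM_{D-j}\le\sum_{j\ge1}\min(\lambda^j,\mathbb EM_{D-1}),$$

which tends to 0 uniformly in $\mu$. $\square$

## 6. Proof of Theorem 2

It suffices to verify (A) and (B) along an arbitrary sequence $k=k(n)$. Write $\Sigma=\{0,\dots,k-1\}$, $X=\{1\}\times\Sigma^n$ and $m=n+1$.

An affine subspace of $\mathbb R^n$ of codimension $j$ contains at most $k^{n-j}$ grid points, since it projects injectively onto some $n-j$ coordinates. So the uniform measure on $X$ is $\frac12$-spread, and Theorem 4 gives (B).

For (A) we adapt Odlyzko's argument [18]. The sample points are distinct whp. Suppose $I$ is a minimal index set whose span contains a further point $y\in X$, and let $s=|I|$. Then the $x_i$ with $i\in I$ are independent, $s\ge2$, and $y=\sum_{i\in I}c_ix_i$ with nonzero rational coefficients summing to 1.

Each of the $n$ nonconstant coordinates of these sample points gives a vector $\xi\in\Sigma^I$ with $c\cdot\xi\in\Sigma$. For fixed $I$, these $n$ vectors are independent and uniform. For fixed $c$, put $p(c)=\mathbb P(c\cdot\xi\in\Sigma)$.

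Let $h$ be the largest absolute value of a numerator or denominator of the $c_i$ in lowest terms, attained by $c_i=a/b$. Fix all entries of $\xi$ except $\xi_i$. Admissible values of $\xi_i$ differ by multiples of $b$, and the corresponding values of $c\cdot\xi$ differ by multiples of $a$. So $p(c)\le\lceil k/h\rceil/k$.

Fix $I$ with $s\le n/36$. There are three cases.

*Case $h=1$.* All $c_i$ are $\pm1$, so $s\ge3$. Condition on all but three entries. Then $c\cdot\xi$ is a constant plus three independent uniform elements of $\Sigma$. Consider the events that all three are below $(k-1)/3$, and that all three are above $2(k-1)/3$. Each has probability at least $1/64$. Their sums differ by more than $k-1$, so $c\cdot\xi\notin\Sigma$ throughout one of them. This case has probability at most $2^s(63/64)^n$.

*Case $2\le h\le k$.* Here $p(c)\le\min(2/3,2/h)\le h^{-1/3}$. There are at most $(2h^2)^s\le h^{3s}$ choices of $c$. This case has probability at most $\sum_{h\ge2}h^{3s-n/3}=O(2^{-n/4})$.

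*Case $h>k$.* Here $p(c)\le1/k$. By independence of the $x_i$, the constant coordinate and some $s-1$ other coordinates determine $c$ from the corresponding entries of $y$. Choose these coordinates, expose them, and choose the entries of $y$. The remaining coordinates are independent of the resulting $c$. This case has probability at most

$$\binom n{s-1}k^{s-1}k^{-(n-s+1)}\le\binom n{s-1}2^{2s-n}.$$

Sum these bounds over all $I$ with $|I|\le\kappa m$. For a small absolute $\kappa>0$, the total tends to 0 uniformly in $k$. So (A) holds, and Theorem 3 gives

$$P(k,n)\sim2\binom{k^n-1}n\sim\frac{2k^{n^2}}{n!}.\qquad\square$$

## 7. Proof of Theorem 1

The case $d=1$ is covered by Theorem 2. Take any sequence $d=d(n)$ with $2\le d\le10^{-4}n$. Put $N=2^n$ and $m=m_{n,d}$, so that $m\le2^{n/100}$. In this section $x_1,x_2,\dots$ are independent uniform vertices of the cube. We verify (A) and (B) for the vectors $\phi(x_i)$.

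### 7.1 Counting biased binary polynomials

Let $\mathrm{RM}(n,d)$ be the space of functions $\mathbb F_2^n\to\mathbb F_2$ of degree at most $d$. Let $\operatorname{wt}f$ be the fraction of points where $f=1$, and let $B_f=1-2\operatorname{wt}f$ be the bias. Let $W_{n,d}(\beta)$ count the $f\in\mathrm{RM}(n,d)$ with $\operatorname{wt}f\le\beta$. We use the standard fact that every nonzero $f$ has weight at least $2^{-d}$.

The next lemma follows the derivative method of Kaufman, Lovett and Porat [15] and of Sberlo and Shpilka [19]. Its use in first-moment bounds follows [7] and [4]. We prove the form we need.

**Lemma 10.**

(a) If $0\le d\le n/5000$ and $0<\beta\le1/48$, then $\log_2W_{n,d}(\beta)\le\beta m_{n,d}/10$.

(b) Let $n$ be large, $2\le d\le10^{-4}n$ and $2^{-n/5}\le b\le1$. For uniform $f\in\mathrm{RM}(n,d)$,

$$\mathbb P(B_f\ge b)\le2^{1-g(b)},\qquad g(b):=\max\{0.99\,b^{1/10}m,\ n^2/10\}.$$

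*Proof.* Let $\mathcal F\subset\mathrm{RM}(n,d)$ be invariant under invertible affine maps of $\mathbb F_2^n$. Split the cube into *blocks*, the cosets of the span of the first $t$ coordinate vectors. A block is *bad* for $f$ if $f=1$ on at least half of it.

Suppose each block is bad with probability at most $\eta$ for uniform $f\in\mathcal F$. Then at least half of the members of $\mathcal F$ have at most a $2\eta$ fraction of bad blocks. If two such members have the same derivatives in the first $t$ coordinate directions, their sum is constant on blocks. Wherever the sum is 1, the block is bad for one of them. So the sum is a member of $\mathrm{RM}(n-t,d)$ of weight at most $4\eta$. If $\Delta$ is the number of $t$-tuples of derivatives arising from $\mathcal F$, then

$$|\mathcal F|\le2\,\Delta\,W_{n-t,d}(4\eta).\tag{6}$$

The affine group is 2-transitive. So, conditionally on $\operatorname{wt}f$, the values of $f$ at two distinct points are distributed as two draws without replacement from its $N$ values.

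(a) Take $\mathcal F=\{\operatorname{wt}f\le\beta\}$ and $t=2$. We may use $\eta=6\beta^2$, so $4\eta\le\beta/2$. Each derivative has degree at most $d-1$ and weight at most $2\beta$. Write $L_d=\log_2W_{n,d}$. Since $W_{n-2,d}\le W_{n,d}$, (6) gives

$$L_d(\beta)\le1+2L_{d-1}(2\beta)+L_d(\beta/2).$$

Induct on $d$ and, for fixed $d$, on the number of halvings needed to bring $\beta$ below $2^{-d}$. The claim is trivial when $\beta<2^{-d}$, which includes the case $d=0$.

Otherwise, use $m_{n,i}\ge4999\,m_{n,i-1}$ for $1\le i\le d$. This gives $\beta m_{n,d}\ge2499$. Also $L_{d-1}(2\beta)\le96\beta m_{n,d-1}$: this follows by induction if $2\beta\le1/48$, and is trivial if not. Therefore

$$L_d(\beta)\le\Bigl(\frac1{2499}+\frac{192}{4999}+\frac1{20}\Bigr)\beta m_{n,d}\le\frac{\beta m_{n,d}}{10}.$$

(b) Take $\mathcal F=\{B_f\ge b\}$, and let $t$ be least with $2^t\ge192/b^2$. Then $t\le9+2\log_2(1/b)\le n/2$. Given $B_f$, the average of $(-1)^f$ on a block has mean at least $b$ and variance at most $2^{-t}$. By Chebyshev's inequality we may use $\eta=1/192$.

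Put $m'=m_{n-t,d}$. The map sending $f$ to its $t$ derivatives is linear with kernel of dimension $m'$, so $\Delta\le2^{m-m'}$. By (6) and part (a),

$$\mathbb P(B_f\ge b)\le2^{1-(479/480)m'}.$$

Since $d\ge2$ and $n-t\ge n/2$, we have $m'\ge n^2/8$. Deleting one of at least $n/2$ variables removes at most a fraction $2d/n\le1/5000$ of the monomials. So also

$$m'\ge(1-1/5000)^tm\ge0.998\,b^{1/10}m .$$

These two bounds give $(479/480)m'\ge g(b)$. $\square$

The function $b^{-1/10}\log_2(1+b)$ is increasing on $(0,1]$, and is below $0.98$ at $b=23/24$. Hence

$$(1+b)^m\,2^{-g(b)}\le2^{-g(b)/99}\le2^{-n^2/990}\qquad(0<b\le23/24).\tag{7}$$

### 7.2 Condition (A)

Take $\kappa=1/4$. The sample points are distinct whp. Suppose the span condition fails for some $I$, with further point $y$. Then the vectors $\phi(y)$ and $\phi(x_i)$, $i\in I$, are dependent over $\mathbb R$, and hence over $\mathbb F_2$. So some nonempty subset of them sums to zero modulo 2.

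This subset has at least 8 elements. Indeed, among at most 7 distinct vertices, one can be isolated by fixing at most two coordinates, and therefore by a polynomial of degree at most 2.

It follows that for some $7\le s\le m/4$, a sum of $s$ sample vectors equals a vector $\phi(y')$ modulo 2. By orthogonality of characters,

$$\mathbb P\bigl(\phi(x_1)+\dots+\phi(x_{s+1})\equiv0\bmod2\bigr)=\mathbb E_fB_f^{s+1}.$$

So the probability of such a failure is at most

$$N\,\mathbb E_f\sum_{7\le s\le m/4}\binom ms|B_f|^{s}.\tag{8}$$

The polynomials with $|B_f|\le2^{-n/5}$ contribute at most $N\sum_{s\ge7}(m2^{-n/5})^s=o(1)$.

There are at most $N$ other values $b$ of $|B_f|$. Each has probability at most $4\cdot2^{-g(b)}$, by Lemma 10(b) and the symmetry $f\mapsto f+1$.

* If $b\le23/24$, the inner sum in (8) is at most $(1+b)^m$, and (7) applies.
* If $b>23/24$, the inner sum is at most $\sum_{s\le m/4}\binom ms\le2^{0.82m}\le2^{(98/99)g(b)}$.

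Together these values contribute at most $4N^22^{-n^2/990}=o(1)$. This proves (A).

### 7.3 Condition (B)

Fix $D$ and put $\varepsilon=2^{-D-1}$. We first show that whp

$$\text{every nonzero }f\in\mathrm{RM}(n,d)\text{ vanishing at }x_1,\dots,x_{m-D}\text{ has }B_f\le\varepsilon.\tag{9}$$

A polynomial of bias $b$ vanishes at these points with probability $((1+b)/2)^{m-D}$. By Lemma 10(b) and (7), the expected number of such polynomials with $\varepsilon<b\le23/24$ is at most $N2^{D+1}2^{-n^2/990}=o(1)$.

Nonzero polynomials of larger bias have weight $\beta\in[2^{-d},1/48]$. For these, $\beta m\ge2^{-d}m_{n,d}\ge m_{n,2}/4\ge n^2/8$. By Lemma 10(a), their expected number is at most

$$\sum_\beta2^{\beta m/10}e^{-\beta(m-D)}\le Ne^{D}e^{-n^2/16}=o(1).$$

This proves (9).

Condition on $x_1,\dots,x_{m-D}$ satisfying (9). Choose a real subspace $U\subset\mathbb R^m$ of codimension exactly $D$ that contains $\phi(x_1),\dots,\phi(x_{m-D})$. We claim that the law of $\phi(x)$ in $\mathbb R^m/U$ is $\frac34$-spread.

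Let $V\supset U$ have codimension $j$, where $1\le j\le D$. The integer vectors orthogonal to all $\phi(x)\in V$ form a direct summand of $\mathbb Z^m$ of rank at least $j$. Reducing modulo 2 gives a subspace $\mathcal L\subset\mathrm{RM}(n,d)$ of dimension at least $j$. Its members vanish at every $x$ with $\phi(x)\in V$, and in particular at $x_1,\dots,x_{m-D}$. By orthogonality of characters and (9),

$$\mathbb P(\phi(x)\in V)\le\frac1{|\mathcal L|}\sum_{f\in\mathcal L}B_f\le2^{-j}+\varepsilon\le(3/4)^j .$$

This proves the claim.

If $\phi(x_m)$ lies in the real span of $\phi(x_1),\dots,\phi(x_{m-1})$, then the images of the last $D$ sample vectors in $\mathbb R^m/U$ are dependent. Let $\sigma_D$ be the supremum of the dependence probability over $\frac34$-spread measures on $\mathbb R^D$. We have shown that the limit superior of the probability in (B) is at most $\sigma_D$, for every $D$. By Theorem 4, $\sigma_D\to0$. So (B) holds.

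Theorem 3 now gives $T_{n,d}\sim Q(2^n,m)$. The sequence $d(n)$ was arbitrary, so the convergence is uniform. Step 1 of Section 4 gives the interpolation statement from the introduction. $\square$

## 8. What remains open

The conjecture $T_{n,d}\sim Q(2^n,m_{n,d})$ remains open for $10^{-4}n<d<n/2$. The constant $10^{-4}$ enters only in Section 7 and has not been optimized. Our error terms are not explicit, so for $k=2$ and $d=1$ Xie's estimate is sharper. Theorem 2 requires $n\to\infty$, and does not give the leading constant of $P(k,n)$ for fixed $n\ge3$ as $k\to\infty$.
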